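# The skew Loebl–Komlós–Sós conjecture in arbitrary host graphs, up to a power-saving error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that, for all $n$, $k$ and $0<r\le 1/2$, every $n$-vertex graph with at least $rn$ vertices of degree at least $k+Ck^{31/32}$ contains every tree on at most $k$ vertices that has a colour class of size at most $rk$. Klimošová, Piguet and Rozhoň proved this with error $o(k)$ when $r$ is fixed and $k$ is linear in $n$. Our proof is elementary and uses no regularity lemma.

## 1. Introduction

Loebl, Komlós and Sós conjectured that a graph in which at least half of the vertices have degree at least $k-1$ contains every tree on $k$ vertices. Klimošová, Piguet and Rozhoň [6] proposed the following generalisation.

**Conjecture.** Let $0<r\le 1/2$. Every $n$-vertex graph with at least $rn$ vertices of degree at least $k-1$ contains every tree on at most $k$ vertices that has a colour class of size at most $rk$.

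### Previous results

To my knowledge, the best results for general trees are as follows. Here *dense* means that $k\ge\gamma n$ for a fixed $\gamma>0$ and that $n$ is large.

* **General $r$, dense hosts.** Klimošová, Piguet and Rozhoň [6] proved the conjecture with degree $(1+\eta)k$, for fixed $r$ and $\eta>0$. They suggested the sparse case as a direction for further work.
* **$r=1/2$, dense hosts.** Following Ajtai, Komlós and Szemerédi [1], Zhao [11], and Piguet and Stein [7], the exact conjecture was proved by Cooley [2] and by Hladký and Piguet [5].
* **$r=1/2$, arbitrary hosts.** In a series of four papers, Hladký, Komlós, Piguet, Simonovits, Stein and Szemerédi [4] proved that $(1/2+\eta)n$ vertices of degree at least $(1+\eta)k$ suffice when $k\ge k_0(\eta)$.

Two recent advances do not cover this problem. Pokrovskiy's hyperstability theorem [8] transfers embedding results from dense to sparse hosts (see [3] for an application), but only for trees of bounded degree. The Erdős–Sós conjecture was proved in 2026 by GPT-6 Astra (see [9, 10]), but it requires average degree greater than $k-2$. A clique on $rk$ vertices joined to an independent set on $(1-r)k$ vertices satisfies the hypothesis of the conjecture above, yet has average degree at most $3k/4$.

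### The new result

**Theorem 1.** There is an absolute constant $C$ such that the following holds for all positive integers $n,k$ and all $0<r\le 1/2$. Every $n$-vertex graph with at least $rn$ vertices of degree at least
$$k+Ck^{31/32}$$
contains every tree on at most $k$ vertices that has a colour class of size at most $rk$.

In particular, degree $(1+\eta)k$ suffices whenever $k\ge (C/\eta)^{32}$. This strengthens the main theorem of [6] in three ways: it removes the density assumption, it is uniform in $r$, and it has a power-saving error. For $r=1/2$ it strengthens the theorem of [4] and gives a short proof of it.

For fixed $r$, both the degree and the proportion $r$ are asymptotically optimal. Stars show this for the degree. For the proportion, join a clique on $\lfloor rk\rfloor-1$ vertices to an independent set of suitable size, as in [6]. I do not prove the exact conjecture, and I have not optimised the exponent.

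### Method

Cutting a tree into a few *seeds* and many small *shrubs* goes back to [1, 5, 7]. From [6] I take the ideas of postponing leaves, sorting shrubs by skew, and embedding some shrubs with their colour classes interchanged. Lemma 3 is a vertex-level substitute for the matching structure in [6].

The main new device is to split the host randomly into *pools*, which are processed in order. One colour class of each shrub goes into the current pool, and the other goes into vertices left over in earlier pools. The second class therefore never consumes a neighbourhood that is currently being used for the first. A degree count, together with a peeling argument (Lemma 5), then replaces regularity.

## 2. Reductions and parameters

Write $\deg(v,Z)=|N(v)\cap Z|$. Let $G$ and $T$ be the graph and the tree in Theorem 1. We may assume that $T$ has an edge.

Let $A$ be the smaller colour class of $T$. Attach new leaves to a vertex of $A$ until $T$ has $k$ vertices, and let $B$ be the other class. Put $a=|A|$ and $b=|B|$. Then $1\le a\le b$ and $a+b=k$. The set $L_0$ of vertices satisfying the degree condition has size at least $an/k$.

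Root $T$ in $B$. A *$B$-leaf* is a vertex of $B$ with no children. A $B$-leaf whose parent is mapped into $L_0$ can always be embedded greedily at the end.

**Lemma 2.** If all vertices of $L_0$ have degree at least $k+4a$, then $G$ contains $T$.

*Proof.* Let $T'$ be $T$ without its $B$-leaves. Each vertex of $B$ in $T'$ has a child, so both classes of $T'$ have size at most $a$. It suffices to embed $T'$ with $A$ mapped into $L_0$.

If $G[L_0]$ has a subgraph of minimum degree at least $2a$, embed $T'$ there greedily. Otherwise $e(G[L_0])<2a|L_0|$, so more than $k|L_0|\ge an$ edges join $L_0$ to its complement. These edges contain a bipartite subgraph of minimum degree greater than $a$, and we again embed greedily. ∎

Since $4a\le2k$, Lemma 2 proves the theorem for bounded $k$ if $C$ is large enough. From now on $k$ exceeds a sufficiently large absolute constant. Put
$$J=\lfloor k^{1/32}\rfloor,\qquad \varepsilon=1/J,\qquad K=\lceil(1+40\varepsilon)k\rceil .$$
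We use without comment that $\varepsilon$ is sufficiently small. For $C\ge81$, all vertices of $L_0$ have degree at least $K$. By Lemma 2 we may assume that
$$a\ge\varepsilon k .$$

Mark $K$ edges at each vertex of $L_0$, and delete all unmarked edges of $G$. At most $2\varepsilon|L_0|$ vertices now have degree greater than $K/\varepsilon$. Let $L$ be $L_0$ without these vertices, and put $S=V(G)\setminus L$ and $\nu=|L|$. Then
$$K\le\deg(v)\le 2k/\varepsilon\quad(v\in L),\qquad n\le(1+3\varepsilon)k\nu/a\le2\nu/\varepsilon. \tag{1}$$

Finally, put
$$h=\varepsilon^3k,\qquad D=\varepsilon^{18}k,\qquad \ell=\lfloor\varepsilon^{23}k\rfloor,\qquad s=\varepsilon^{-24}.$$
Since $k\ge\varepsilon^{-32}$ and $a\ge\varepsilon k$, we have
$$5\ell\le h\le\varepsilon^2a,\qquad 3(k/\ell+1)\le s\le\varepsilon^8k .$$

## 3. Many edges are suitable for the seeds

**Lemma 3.** There are $L^\circ\subseteq L$, a number $m\in[0,1]$, and a set $E_0$ of at least $\varepsilon^3k\nu/8$ ordered pairs $(x,y)$ of adjacent vertices with $x\in L^\circ$, such that the following holds. Write
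$$d^\circ(u)=\deg(u,L^\circ),\qquad Z(x,\tau)=\{u\in N(x)\setminus L^\circ: d^\circ(u)\ge\tau\}.$$
Then every $(x,y)\in E_0$ satisfies:

* **(C1)** $d^\circ(y)\ge(1+20\varepsilon)a$.
* **(C2)** If $m<1$, then $d^\circ(x)\ge k-mb+10\varepsilon k$.
* **(C3)** If $m>0$, then $|Z(x,\tau)|\ge(m+20\varepsilon)a-\tau$ for all real $\tau\ge0$.

*Proof.* Let $\alpha=(1+20\varepsilon)a$ and $\lambda=(1+8\varepsilon)b/a\ge1$. By (1), the inequality $k\le2b$, and the choice of $K$,
$$|S|\le(1+6\varepsilon)b\nu/a\le(1-\varepsilon)\lambda\nu,\qquad K\ge\alpha+\lambda\alpha+\varepsilon k. \tag{2}$$
Write $d(u)=\deg(u,L)$, and call $u$ *rich* if $d(u)\ge\alpha$. For $v\in L$, define
$$\omega(v)=\sum_{u\in N(v)\cap S}\frac1{d(u)}.$$
For every $\tau\ge0$,
$$|\{u\in N(v)\cap S:d(u)<\tau\}|\le\tau\,\omega(v). \tag{3}$$
Let $Q=\{v\in L:\omega(v)\le\lambda\}$. Let $Q_1$ consist of the vertices of $Q$ with at least $\varepsilon k$ rich neighbours, and put $Q_2=Q\setminus Q_1$.

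**Case 1: $|Q_1|\ge\varepsilon\nu/4$.** Take $L^\circ=L$. Fix $x\in Q_1$ and put $\mu=\deg(x,S)/\lambda$. By (3), $|Z(x,\tau)|\ge\lambda(\mu-\tau)$. Hence $|Z(x,\tau)|\ge\mu-\tau$ for all $\tau\ge0$.

Let $m_x$ be the largest element of $\{\varepsilon,2\varepsilon,\dots,1\}$ with $(m_x+20\varepsilon)a\le\mu$, or $0$ if there is none. Then (C3) holds with $m=m_x$. If $m_x<1$, then
$$\deg(x,S)=\lambda\mu<(1+8\varepsilon)(m_x+21\varepsilon)b\le m_xb+30\varepsilon k,$$
which gives (C2).

At least $\varepsilon^2\nu/8$ vertices of $Q_1$ have the same value $m_x=m$. Let $E_0$ consist of the pairs $(x,y)$ in which $x$ is one of them and $y$ is a rich neighbour of $x$.

**Case 2: $|Q_1|<\varepsilon\nu/4$.** Let $P$ be the set of non-rich vertices of $L$. A vertex of $Q_2$ has fewer than $\varepsilon k$ rich neighbours, and by (3) it has at most $\lambda\alpha$ non-rich neighbours in $S$. By (2), it has at least $\alpha$ neighbours in $P$. In particular it is rich, so $Q_2\cap P=\emptyset$.

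Take $L^\circ=L\setminus Q_2$ and $m=1$. Since $P\subseteq L^\circ$, every $y\in Q_2$ has $d^\circ(y)\ge\alpha$. For $x\in L^\circ$, put
$$\omega^\circ(x)=\sum_{u\in N(x)\cap S}\frac1{d^\circ(u)}\ge\omega(x),\qquad q(x)=\deg(x,Q_2).$$
Let
$$P_0=\{x\in P:\omega^\circ(x)\le\lambda(1+q(x)/\alpha)\},$$
and let $E_0$ consist of the adjacent pairs in $P_0\times Q_2$. Then (C1) holds and (C2) is vacuous.

We next bound $|E_0|$. Every $x\in L\setminus Q$ has $\omega^\circ(x)>\lambda$. On the subset $P\setminus(P_0\cup Q_1)$ of $L\setminus Q$, we have the stronger bound $\omega^\circ(x)>\lambda+\lambda q(x)/\alpha$. Moreover,
$$\sum_{x\in P}q(x)\ge\alpha|Q_2|,\qquad \sum_{x\in P_0}q(x)=|E_0|,\qquad \sum_{x\in P\cap Q_1}q(x)\le\alpha|Q_1|.$$
Therefore
$$\begin{aligned}
|S|\ge\sum_{x\in L^\circ}\omega^\circ(x)
&\ge\lambda(\nu-|Q_1|-|Q_2|)+\frac\lambda\alpha\bigl(\alpha|Q_2|-|E_0|-\alpha|Q_1|\bigr)\\
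&=\lambda\bigl(\nu-2|Q_1|-|E_0|/\alpha\bigr).
\end{aligned}$$
With (2), this gives $|E_0|\ge\varepsilon\alpha\nu/2\ge\varepsilon^2k\nu/2$.

It remains to check (C3) for $x\in P_0$ and $0\le\tau\le\alpha$. As $x$ is not rich, $\deg(x,S)\ge K-\alpha\ge\lambda\alpha$. The analogue of (3) for $\omega^\circ$ gives
$$|Z(x,\tau)\cap S|\ge\lambda\alpha-\lambda(1+q(x)/\alpha)\tau\ge\lambda(\alpha-\tau-q(x)).$$
Hence $|Z(x,\tau)\cap S|\ge\alpha-\tau-q(x)$. The $q(x)$ neighbours of $x$ in $Q_2$ also belong to $Z(x,\tau)$, so (C3) follows. ∎

Fix $L^\circ$, $m$ and $E_0$ as in Lemma 3, and put
$$\sigma=\varepsilon ma+h .$$

## 4. The pools

We shall partition $V(G)$ into $J+4$ *pools*
$$V_*,\ V_{-1},\ V_0,\ V_1,\dots,V_{J+1}.$$
Write $V^+=V_1\cup\dots\cup V_{J+1}$. For $W\subseteq L\cap V^+$, write $W_j=W\cap V_j$.

A vertex $w\in W_j$ is *weak in $W$* if more than $\varepsilon k/2$ of its neighbours $u$ satisfy $\deg(u,W_j)<D$. The set $W$ is *stable* if it has no weak vertex and each of its vertices has at least $\varepsilon k+h$ neighbours in every pool.

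**Lemma 4.** There are a partition into pools, stable sets $W'\subseteq W$, and nonempty sets $X\subseteq L\cap V_*$ and $Y\subseteq V_*$, such that the following hold for all $1\le j\le J+1$.

* **(S1)** Every vertex of $X\cup W'$ has at least $s$ neighbours in $Y$. Every vertex of $Y$ has at least $s$ neighbours in $X$.
* **(S2)** Every $y\in Y$ has $\deg(y,W'_j)\ge\varepsilon a+2h$.
* **(S3)** If $m<1$, every $x\in X$ has $\deg(x,W_j)\ge\varepsilon(k-mb)+2h$.
* **(S4)** If $m>0$ and $0\le t\le\sigma$, every $x\in X$ has more than $\sigma-t$ neighbours $u\in V_j\setminus W$ with $\deg(u,W_j)\ge t+h$.

*Proof.* **Step 1: a random partition.** Put each vertex in a uniformly random pool, independently. Let $p=1/(J+4)\ge\varepsilon-4\varepsilon^2$. Call a set $Z$ *balanced* if every pool contains at least $p|Z|-\varepsilon^4(|Z|+k)$ of its vertices. By Hoeffding's inequality, a fixed set is unbalanced with probability at most $(J+4)\exp(-2\varepsilon^8k)\le k^{-10}$.

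Define the increasing function
$$f(z)=\varepsilon(1-5\varepsilon)z-2\varepsilon^4k .$$
For a balanced set $Z$ and any pool $V_i$,
$$|Z\cap V_i|\ge f(|Z|)+\varepsilon^3|Z|+\varepsilon^4k. \tag{4}$$

Let $E_1$ consist of the pairs $(x,y)\in E_0$ for which $x,y\in V_*$ and all the sets
$$N(u)\cap L^\circ\quad(u\in N(x)\cup\{x\}),\qquad Z(x,\tau)\quad(\tau\ge0)$$
are balanced. For each $x$ there are at most $2(\deg(x)+1)\le k^2$ distinct such sets. Thus
$$\mathbb E|E_1|\ge(p^2-k^{-8})|E_0|\ge\varepsilon^5k\nu/9 .$$
Let $R_0$ be the set of $w\in L$ for which $N(w)$ is unbalanced. Since $\mathbb E|R_0|\le k^{-10}\nu$, we can fix a partition with
$$|E_1|-k^3|R_0|\ge\varepsilon^5k\nu/10 .$$
As $|E_1|\le k^2\nu$, it follows that $|R_0|\le\nu/k$. Every vertex of $L\setminus R_0$ has at least $f(K)\ge\varepsilon k+h$ neighbours in every pool.

**Step 2: the set $W$.** We use the following observation twice.

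> $(\ast)$ Suppose that vertices are deleted one at a time, by any rule, from a subset of $L\cap V^+$. The vertices that are weak in the current set when they are deleted have total degree at most $16\varepsilon^{14}k\nu$.

Indeed, when such a vertex $w\in V_j$ is deleted, charge each pair $(u,j)$ for which $u\in N(w)$ has fewer than $D$ neighbours in the part of the current set lying in $V_j$. Each pair is charged at most $D$ times, and each such deletion makes more than $\varepsilon k/2$ charges. By (1), there are at most $2n(J+1)D/(\varepsilon k)\le8\varepsilon^{15}\nu$ such deletions. Each deleted vertex has degree at most $2k/\varepsilon$, which proves $(\ast)$.

Starting from $(L^\circ\cap V^+)\setminus R_0$, delete weak vertices until none remains. The resulting set $W$ is stable. The set $R=(L^\circ\cap V^+)\setminus W$ has total degree at most $17\varepsilon^{14}k\nu$.

Call a vertex $u$ *damaged* if $\deg(u,R)>\varepsilon^3d^\circ(u)$, and let $R'$ be the set of damaged vertices. Then
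$$\sum_{u\in R\cup R'}d^\circ(u)\le18\varepsilon^{11}k\nu. \tag{5}$$
Obtain $E_2$ from $E_1$ by discarding each pair $(x,y)$ with $y\in R'$ or with $\deg(x,R\cup R')>\varepsilon^4k$. By (5), the first condition discards at most $18\varepsilon^{11}k\nu$ pairs. The second holds for at most $18\varepsilon^7\nu$ vertices $x\in L^\circ$, so it discards at most $36\varepsilon^6k\nu$ pairs. Hence
$$|E_2|\ge\varepsilon^5k\nu/11 .$$

Let $(x,y)\in E_2$. By (4),
$$\deg(u,W_j)\ge f(d^\circ(u))\quad\text{if $u=x$ or $u$ is an undamaged neighbour of $x$.} \tag{6}$$
Together with (C2), this shows that $x$ satisfies (S3).

We claim that $x$ also satisfies (S4). Since $\sigma\le(1+\varepsilon)\varepsilon a$ and $\varepsilon k\le a$, for $0\le t\le\sigma$ we have
$$f(t/\varepsilon+9\varepsilon a)\ge t+4\varepsilon^2a-52\varepsilon^3a\ge t+h. \tag{7}$$
Suppose that $m>0$, and put $\tau=t/\varepsilon+9\varepsilon a$. By (C3) and $h\le\varepsilon^2a$,
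$$|Z(x,\tau)|\ge(\sigma-t)/\varepsilon+9\varepsilon a .$$
At most $\varepsilon^4k$ vertices of this set are damaged. By (4), and (7) with $\sigma-t$ in place of $t$, the set contains more than $\sigma-t$ undamaged vertices of $V_j$. These lie outside $L^\circ$, hence outside $W$. By (6) and (7), each has at least $f(\tau)\ge t+h$ neighbours in $W_j$. This proves the claim.

**Step 3: the sets $W'$, $X$ and $Y$.** Start with $W'=W$ and $E=E_2$. At all times let $X$ and $Y$ be the sets of first and second coordinates of the pairs in $E$. Apply the following rules, one at a time, for as long as possible.

1. If a vertex of $X$ is the first coordinate of fewer than $s$ pairs, delete those pairs. Do likewise for $Y$ and second coordinates.
2. If $w$ is weak in $W'$, delete $w$ from $W'$.
3. If $w\in W'$ has fewer than $s$ neighbours in $Y$, delete $w$ from $W'$.
4. If $y\in Y$ has $\deg(y,W\setminus W')>\varepsilon^2d^\circ(y)$, delete all pairs with second coordinate $y$.

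Rule 1 deletes at most $2ns\le4\varepsilon^7k\nu$ pairs in total.

For Rule 4, consider the adjacent pairs $(w,y)$ such that $w$ is deleted from $W'$ while $y\in Y$. Rule 3 produces at most $s\nu$ of these. By $(\ast)$, Rule 2 produces at most $16\varepsilon^{14}k\nu$. When Rule 4 is applied to $y$, more than $\varepsilon^2d^\circ(y)$ of these pairs have second coordinate $y$, and at most $d^\circ(y)$ pairs are deleted from $E$. So Rule 4 deletes at most
$$\varepsilon^{-2}(s\nu+16\varepsilon^{14}k\nu)\le2\varepsilon^6k\nu$$
pairs in total.

Thus $E$ is nonempty at the end. As no rule applies, $W'$ is stable and (S1) holds. Properties (S3) and (S4) were proved in Step 2. Finally, by (6), (C1) and Rule 4, every $y\in Y$ has
$$\deg(y,W'_j)\ge\varepsilon(1-6\varepsilon)(1+20\varepsilon)a-2\varepsilon^4k\ge\varepsilon a+2h .$$
This is (S2). ∎

## 5. Embedding one small tree

Fix the objects given by Lemma 4, and write
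$$O_i=V_{-1}\cup V_0\cup\dots\cup V_i .$$
This is a union of $i+2$ pools.

**Lemma 5.** Let $\widetilde W\in\{W,W'\}$ and $0\le i<j\le J+1$. Suppose that $U\subseteq V(G)$ satisfies
$$|U\cap W_j|\le2\varepsilon k,\qquad |U\cap O_i|\le(i+1)(\varepsilon k+h). \tag{8}$$
Let $v$ have at least $h$ neighbours in $\widetilde W_j\setminus U$. Then every rooted tree on at most $\ell$ vertices embeds in $G-U$ so that its root is mapped to a neighbour of $v$, its vertices at even depth are mapped into $\widetilde W_j$, and its vertices at odd depth are mapped into $O_i$.

*Proof.* Let $H$ be the bipartite subgraph of $G$ consisting of all edges between
$$H_1=\widetilde W_j\setminus U\qquad\text{and}\qquad H_2=\{u\in O_i\setminus U:\deg(u,\widetilde W_j)\ge D\}.$$
By stability and (8), each vertex of $H_1$ has at least $\varepsilon k$ neighbours in $O_i\setminus U$. Since it is not weak, at least $\varepsilon k/2$ of them lie in $H_2$.

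Repeatedly delete from $H$ a vertex of current degree less than $\ell$. We claim that fewer than $h$ vertices of $H_1$ are deleted. Suppose not, and stop when $\lceil h\rceil$ of them have been deleted. Let $Z_1\subseteq H_1$ and $Z_2\subseteq H_2$ be the sets deleted so far.

Each vertex of $Z_2$ has at least $D-\ell\ge D/2$ neighbours in $Z_1\cup(U\cap\widetilde W_j)$. This set has at most $3\varepsilon k$ vertices, each of degree at most $2k/\varepsilon$. Hence $|Z_2|\le12k^2/D$.

Each vertex of $Z_1$ has at least $\varepsilon k/2-\ell\ge\varepsilon k/3$ neighbours in $H$ that were deleted before it. Each vertex of $Z_2$ has fewer than $\ell$ neighbours in $H$ that were deleted after it. Therefore
$$\varepsilon^4k^2/3=h\varepsilon k/3\le\ell|Z_2|\le12\varepsilon^5k^2,$$
which is false for small $\varepsilon$. This proves the claim.

So some neighbour of $v$ in $H_1$ survives, in a subgraph of $H$ of minimum degree at least $\ell$. Map the root to this neighbour and continue greedily. ∎

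## 6. Proof of Theorem 1

### Cutting the tree

**Lemma 6.** There is a set of at most $s$ vertices of $T$, called *seeds* and including the root, with the following properties.

1. Every component of $T$ minus the seeds has at most $\ell$ vertices. These components are called *shrubs*.
2. The parent of every seed in $A$ is a seed.
3. If the root of a shrub lies in $B$, then no seed is a descendant of that root.

*Proof.* Repeatedly choose a deepest vertex whose subtree in the remaining tree has more than $\ell$ vertices. Put it in a set $\Sigma$ and remove that subtree. At the end, add the root of $T$ to $\Sigma$. Then $|\Sigma|\le k/\ell+1$, and all components of $T-\Sigma$ have at most $\ell$ vertices.

The seeds are the vertices of $\Sigma$ together with the following vertices for each $z\in\Sigma\cap A$: the parent of $z$, and every child of $z$ whose subtree meets $\Sigma$.

At most $|\Sigma|$ children are added. Indeed, assign to such a child a topmost vertex $z'$ of $\Sigma$ in its subtree. Then $z$ is the nearest proper ancestor of $z'$ in $\Sigma$, so $z'$ determines the child. Thus there are at most $3|\Sigma|\le s$ seeds.

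All added vertices lie in $B$, which gives property 2. If a shrub has its root in $B$, the parent of that root lies in $\Sigma\cap A$. Since the root was not added, its subtree misses $\Sigma$. The subtree of every seed meets $\Sigma$, so property 3 follows. ∎

Seeds in $A$ will be mapped to $X$, and seeds in $B$ to $Y$. Accordingly, call a shrub an *$X$-shrub* if its root lies in $B$, and a *$Y$-shrub* if its root lies in $A$. By Lemma 6(3), an $X$-shrub with one vertex is a $B$-leaf. We postpone these leaves and no longer count them as shrubs.

The *weight* of a shrub is its number of vertices in $A$. It lies between $1$ and $\ell$. To *prune* a shrub is to remove and postpone its $B$-leaves. By Lemma 6(2), each vertex of $B$ in a pruned shrub has a child in that shrub. Hence
$$|F\cap B|\le|F\cap A|\quad\text{for every pruned shrub }F. \tag{9}$$

We use a simple way of dividing lists. Suppose that the items of a list have sizes in $(0,\ell]$, and that their total size is at most the sum of given nonnegative *capacities* $c_j$. Then the list can be cut into consecutive, possibly empty blocks such that block $j$ has size at most $c_j+\ell$. To do so, close each block as soon as it reaches its capacity.

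Throughout, $U$ denotes the set of vertices of $G$ used so far.

### Stage 1: the seeds and the $Y$-shrubs

Prune all $Y$-shrubs. Let $a_Y$ and $b_Y$ be the total numbers of their remaining vertices in $A$ and in $B$. Put
$$j_0=\left\lceil\frac{b_Y}{\varepsilon b}\right\rceil,\qquad j_1=\left\lceil\frac{a_Y}{\varepsilon a}\right\rceil .$$
By (9) and $a\le b$, we have $j_0\le j_1\le J$.

By Lemma 6(3), the seeds and the pruned $Y$-shrubs together form a subtree containing the root. List them so that each comes after the seed or shrub containing its parent. Cut the sublist of shrubs, by weight, into blocks $1,\dots,j_1$ of capacity $\varepsilon a$ each.

We embed in the listed order. For a shrub in block $j$, we map its vertices in $A$ into $W'_j$ and its vertices in $B$ into $O_i$, where
$$i=\min\{j-1,j_0\}.$$

*Seeds.* Map the root of $T$ to any vertex of $Y$. The parent of any other seed in $B$ has been mapped into $X\cup W'$. The parent of a seed in $A$ is a seed, and has been mapped into $Y$. Only seeds use $V_*$, so (S1) always provides an unused neighbour in the required set.

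*Shrubs.* Consider a shrub in block $j$. All vertices of $B$ in previously embedded shrubs lie in $O_i$. Their number is at most $(i+1)(\varepsilon b+\ell)$. If $i=j-1$, this follows from (9). If $i=j_0$, it follows from $b_Y\le j_0\varepsilon b$. Consequently,
$$|U\cap V_j|\le\varepsilon a+\ell$$
and
$$|U\cap O_i|\le i(\varepsilon a+\ell)+(i+1)(\varepsilon b+\ell)\le(i+1)(\varepsilon k+h).$$
Thus (8) holds. By (S2), the image of the parent seed has at least $h$ unused neighbours in $W'_j$. Lemma 5 embeds the shrub as required.

At the end of this stage,
$$\begin{aligned}
|U\cap O_{j_0}|&\le j_0(\varepsilon k+\ell),\\
|U\cap V_j|&\le\varepsilon a+\ell&&(j_0<j\le j_1),\\
U\cap V_j&=\emptyset&&(j>j_1).
\end{aligned} \tag{10}$$

### Stage 2: the $X$-shrubs

Let $a_X$ and $b_X$ be the total numbers of vertices of the unpruned $X$-shrubs in $A$ and in $B$. By the definitions of $j_0$ and $j_1$,
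$$(J+1-j_1)\varepsilon a\ge a-a_Y\ge a_X,\qquad (J+1-j_0)\varepsilon b\ge b-b_Y\ge b_X. \tag{11}$$

Sort the $X$-shrubs $F$ in nonincreasing order of $|F|/|F\cap A|$. Take the shortest initial segment of weight at least $ma_X$, and call its shrubs *straight*. Call the others *flipped*. There are no straight shrubs if $m=0$, and no flipped shrubs if $m=1$.

The straight shrubs have total weight at most $ma_X+\ell$. By the sorting, they contain at least $m(a_X+b_X)$ vertices. So the flipped shrubs contain at most $(1-m)(a_X+b_X)$ vertices. Prune the straight shrubs, but not the flipped ones.

**Assigning shrubs to rounds.** We use rounds $j=j_0+1,\dots,J+1$.

* Divide the straight shrubs, by weight, among the rounds $j>j_1$, with capacity $\varepsilon ma+\ell$ each. These capacities suffice by (11), since there is at least one such round. Each round receives weight at most $\varepsilon ma+2\ell\le\sigma$.
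* Divide the flipped shrubs by number of vertices. Use capacity $(1-m)\varepsilon b$ for $j_0<j\le j_1$, and $(1-m)\varepsilon k$ for $j>j_1$. By (11), the total capacity is
$$(1-m)\varepsilon\bigl[(J+1-j_0)b+(J+1-j_1)a\bigr]\ge(1-m)(a_X+b_X).$$

We perform the rounds in increasing order. In round $j$, we embed the straight shrubs first and then the flipped shrubs, placing their vertices as follows.

| Shrub | Root | Other vertices in $B$ | Vertices in $A$ |
|---|---|---|---|
| straight | $V_j\setminus W$ | $O_{j-1}$ | $W_j$ |
| flipped | $W_j$ | $W_j$ | $O_{j-1}$ |

**Checking the available space.** Earlier rounds do not use $V_j$. Consider the number of vertices used in $V_j$ during Stage 1, plus the number embedded in round $j$. For $j\le j_1$, this is at most
$$(\varepsilon a+\ell)+((1-m)\varepsilon b+\ell)\le\varepsilon k+h .$$
For $j>j_1$, by (9) and $2a\le k$, it is at most
$$2(\varepsilon ma+2\ell)+((1-m)\varepsilon k+\ell)\le\varepsilon k+h .$$
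Together with (10), this shows that throughout round $j$,
$$|U\cap O_{j-1}|\le|U\cap O_j|\le j(\varepsilon k+h). \tag{12}$$

A straight shrub uses exactly its weight in $W_j$. Since $a+(1-m)b=ma+(1-m)k=k-mb$, in both ranges of $j$ we also have, throughout round $j$,
$$|U\cap W_j|\le\varepsilon(k-mb)+3\ell. \tag{13}$$
By (12) and (13), condition (8) holds with $i=j-1$ throughout the round.

**Embedding the straight shrubs.** Let $F_1,\dots,F_g$ be the straight shrubs of round $j$. If there are any, then $j>j_1$, so $V_j$ is unused at the start of the round. Let $t_e$ be the total weight of $F_1,\dots,F_e$. Weights are positive integers, so
$$t_e+(g-e)\le t_g\le\sigma .$$

By (S4), the image of the parent seed of $F_e$ has more than $g-e$ neighbours $u\in V_j\setminus W$ with $\deg(u,W_j)\ge t_e+h$. We can therefore choose distinct such neighbours $u_g,u_{g-1},\dots,u_1$, in this order. Map the root of each $F_e$ to $u_e$.

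Now, for $e=1,\dots,g$, embed the components of $F_e$ minus its root, one at a time. While we do so, at most $t_e$ vertices of $W_j$ are used. Hence $u_e$ has at least $h$ unused neighbours in $W_j$, and Lemma 5 embeds each component as required.

**Embedding the flipped shrubs.** By (S3) and (13), every vertex of $X$ has at least $2h-3\ell\ge h$ unused neighbours in $W_j$ throughout the round. Lemma 5 therefore embeds each flipped shrub as required.

### The postponed leaves

Only the postponed $B$-leaves remain. Their parents have been mapped into $X\cup W\subseteq L$, where all degrees exceed $k$. We embed these leaves greedily. This completes the embedding of $T$ and proves Theorem 1. ∎
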